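\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\bR{\mathbb R}\def\bC{\mathbb C}\def\bN{\mathbb N}
\def\cD{\mathcal D}\def\cS{\mathcal S}\def\cR{\mathcal R}\def\cH{\mathcal H}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cE{\mathcal E}\def\cO{\mathcal O}
\def\fg{\mathfrak g}\def\fn{\mathfrak n}\def\eps{\varepsilon}
\def\Op{\mathrm{Op}}\def\Re{\mathrm{Re}\,}\def\ad{\mathrm{ad}}

\begin{document}
\title{G\aa rding inequalities on graded Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study lower bounds for pseudo-differential operators with non-negative symbols on graded nilpotent Lie groups. On every such group, we prove a G\aa rding inequality with a positive gain of derivatives. On a stratified group, we show that the sharp G\aa rding inequality, which gains one derivative, holds if and only if the group is abelian or a M\'etivier group. In particular, it is true on the Heisenberg groups. On all the other stratified groups of step two, the best gain is exactly $5-\sqrt{17}$.
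\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article addresses a basic question of microlocal analysis on nilpotent Lie groups: how close to non-negative is an operator whose symbol is non-negative? On $\bR^n$, the answer is the sharp G\aa rding inequality of H\"ormander \cite{Ho66}, extended to systems by Lax and Nirenberg \cite{LN}. It underlies energy estimates and positive commutator arguments, and G\'erard \cite{Ge} used it to show that microlocal defect measures are positive. When Fermanian Kammerer and Fischer \cite{FF} constructed these measures on graded Lie groups, they singled out the absence of a G\aa rding inequality as a major difference with $\bR^n$, and they went round it by means of $C^*$-algebras.

\smallskip

Let us describe the problem. In the calculus of Fischer and Ruzhansky \cite{FR} on a graded group $G$, a symbol $\sigma(x,\pi)$ is a field of operators indexed by the points $x\in G$ and the irreducible representations $\pi$. Given a non-negative symbol of order $m$, one asks for the bound
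\begin{equation}\label{eq_G}
\Re(\Op(\sigma)u,u)\geq-C\|u\|_{(m-\gamma)/2}^2,\qquad u\in\cS(G),
\end{equation}
in the Sobolev norms of the group. We call $\gamma$ the gain. The sharp G\aa rding inequality is the case $\gamma=1$.

On compact Lie groups, the sharp inequality is due to Ruzhansky and Turunen \cite{RT}. On graded groups, Fischer and Ruzhansky \cite{FR13} treated symbols that commute with the spectral measure of a Rockland operator. Inequalities for elliptic symbols were obtained by Cardona, Delgado and Ruzhansky \cite{CDR}, and by Benedetto, Fermanian Kammerer and Fischer \cite{BFF}, who developed a Wick quantisation on groups and also considered the semi-classical calculus. To our knowledge, \eqref{eq_G} was not known for general non-negative symbols on graded groups with any $\gamma>0$, and no counterexample was known for $\gamma=1$.

\medskip

We prove three results, which are stated in Section \ref{subsec_main}.
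\begin{itemize}
\item On every graded group, \eqref{eq_G} holds for some $\gamma>0$.
\item On a stratified group, it holds for $\gamma=1$ if and only if the group is abelian or a M\'etivier group. Thus it is true on the Heisenberg groups $\mathbb H_n$, and false on $\bR\times\mathbb H_1$ and on every stratified group of step at least three.
\item On a stratified group of step two which is not a M\'etivier group, it holds if and only if
$$\gamma\leq\gamma_*:=5-\sqrt{17}=0.8768\ldots$$
\end{itemize}
We do not determine the best gain in step three or more.

\medskip

The Euclidean proof freezes the symbol on balls of radius $\lambda^{-1/2}$ at frequency $\lambda$. One therefore has to cut a function into frequency bands, and on a non-abelian group these cut-offs do not commute with the symbol, even to leading order. We cut instead with an auxiliary operator in which the higher layers of the Lie algebra are overweighted. It almost commutes with every operator of the calculus, and the price is that it only locates $\lambda$ up to a power. In step two, balancing the two errors gives the equation $\gamma^2-10\gamma+8=0$. The counterexamples show that this loss is real. They use vectors which are spread over many frequency scales inside a single representation. On M\'etivier groups, the loss is avoided by freezing the symbol at the guiding centre of the cyclotron motion.

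Several of our tools are classical. The localisation in space is the wave packet argument of C\'ordoba and Fefferman \cite{CF}, in the form given to it on groups in \cite{BFF}. Guiding centres come from the theory of magnetic Hamiltonians. The counterexamples start from the fact that the Weyl quantisation of a non-negative matrix polynomial need not be non-negative \cite{Ho79}.

\medskip

Section \ref{sec_prel} collects what we need about the calculus. In Section \ref{sec_garding}, we state the main results and treat general graded groups. Section \ref{sec_two} is devoted to the inequalities in step two, and Section \ref{sec_counter} to the counterexamples. Two applications are given in Section \ref{sec_app}.

\medskip

\noindent{\it Convention:} We write $A\lesssim B$ for $A\leq CB$. Inequalities between operators are meant in the sense of quadratic forms. Unlabelled norms are Hilbert space norms.

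\section{Preliminaries: graded Lie groups and their calculus}\label{sec_prel}

\subsection{Graded Lie groups}
Let $G$ be a connected and simply connected Lie group with graded Lie algebra $\fg=\oplus_{j\geq1}\fg_j$. We fix a basis $(X_k)$ of homogeneous elements, with weights $\upsilon_k\geq1$, and we use exponential coordinates. The dilations are denoted by $D_r$, the homogeneous dimension by $Q$, and the homogeneous degree of $X^\alpha$ by $[\alpha]$. The elements of $\fg$ act as left-invariant vector fields. They generate the right translations $T(z)u(x)=u(xz)$. For a representation $\pi$, we set $r\cdot\pi=\pi\circ D_r$.

We fix a positive Rockland operator $\cR$ and put
$$\Lambda=(1+\cR)^{1/\deg\cR},\qquad\|u\|_s=\|\Lambda^su\|.$$
The group is \emph{stratified} when $\fg_1$ generates $\fg$. We then take for $\cR$ a non-negative sub-Laplacian $\cL$. A stratified group of step two is a \emph{M\'etivier group} when the form $\omega_\zeta(U,V)=\zeta([U,V])$ is non-degenerate on $\fg_1$ for every non-zero $\zeta\in\fg_2^*$. Equivalently, $[U,\fg_1]=\fg_2$ for every non-zero $U\in\fg_1$.

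\subsection{Symbols and kernels}
We write operators and their symbols in terms of kernels:
$$\Op(\sigma)u(x)=\int_G\kappa(x,z)u(xz)\,dz,\qquad\sigma(x,\pi)=\int_G\kappa(x,z)\pi(z)\,dz.$$
Multiplication of $\kappa$ by $z^\alpha$ defines the difference operator $\Delta^\alpha$. The class $S^m$ consists of the symbols such that $\pi(\Lambda)^{[\alpha]-m}X_x^\beta\Delta^\alpha\sigma$ is uniformly bounded for all $\alpha,\beta$, and $\Psi^m=\Op(S^m)$. A symbol is \emph{non-negative} when $\sigma(x,\pi)\geq0$ for every $x$ and almost every $\pi$. This means that all the frozen convolution operators $\Op(\sigma(y,\cdot))$, $y\in G$, are non-negative.

We use the following results of \cite[Chapter 5]{FR}, recalled in \cite[Section 3]{FF}. They all hold with bounds in terms of seminorms.
\begin{itemize}
\item Products and adjoints in the calculus are given by products and adjoints of symbols, modulo terms whose order is lower by one. An operator in $\Psi^m$ is bounded from $\|\cdot\|_s$ to $\|\cdot\|_{s-m}$.
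\item If $|f^{(l)}(\lambda)|\lesssim(1+\lambda)^{m/\deg\cR-l}$ for all $l$, then $f(\cR)\in\Psi^m$.
\item Kernels are smooth and rapidly decreasing away from $z=0$. The kernels of symbols in $S^{-\infty}$ are the \emph{Schwartz families}, that is, the functions $k$ such that each $X_x^\beta k(x,\cdot)$ is bounded in $\cS(G)$.
\end{itemize}

Let $(\psi_j(\cR))_{j\geq0}$ be a dyadic partition of unity at the frequencies $\Lambda\approx2^j$, and let $\sigma\in S^m$. For every real $b$, the symbols $2^{j(b-m)}\sigma\psi_j(\pi(\cR))$ are bounded in $S^b$. After rescaling, this gives
\begin{equation}\label{eq_dyadic}
\kappa(x,z)=\sum_{j\geq0}2^{j(m+Q)}k_j(x,D_{2^j}z),
\end{equation}
with uniformly bounded Schwartz families $k_j$. For $j\geq1$, all the moments of $k_j(x,\cdot)$ vanish, since any power of $\cR$ can be factored out of $\psi_j(\cR)$. Rescaling also shows that, if $k$ is a Schwartz family and $0<r\leq1$, then the operator $K$ with kernel $r^{-Q}k(x,D_{1/r}z)$ is bounded in $\Psi^0$ and satisfies
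\begin{equation}\label{eq_bump}
|(Ku,u)|\leq C_b\|(1+r\Lambda)^{-b}u\|^2,\qquad b\geq0.
\end{equation}

\begin{lemma}\label{lem_mult}
Let $\kappa$ be the kernel of a symbol in $S^0$. Let $b\in C^\infty(G)$ be constant outside a compact set, and vanish at $0$ to homogeneous order $n\geq1$. For $0<r\leq1$, the operator $K$ with kernel $b(D_{1/r}z)\kappa(x,z)$ satisfies $|(Ku,u)|\lesssim r^{-n}\|u\|_{-n/2}^2$.
\end{lemma}

\begin{proof}
We use \eqref{eq_dyadic}. If $2^jr\geq1$, the product of the $j$-th term by $b(D_{1/r}z)$ is $(2^jr)^{-n}$ times a bounded Schwartz family at scale $2^{-j}$. If $2^jr<1$, we write $b=b_\infty+b_0$ with $b_\infty$ constant and $b_0\in\cD(G)$. The contribution of $b_\infty$ has the same form. That of $b_0$ is $(2^jr)^Q$ times a bounded Schwartz family at scale $r$. By \eqref{eq_bump}, the form of $K$ is dominated by
$$\sum_{j\geq0}(2^jr)^{-n}(1+2^{-j}\Lambda)^{-2n}+(1+r\Lambda)^{-n}\lesssim(r\Lambda)^{-n}.\qedhere$$
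\end{proof}

\begin{lemma}\label{lem_comm}
If $P\in\Psi^m$, then $[X_k,P]\in\Psi^m+\sum_{\upsilon_l>\upsilon_k}\Psi^{m+\upsilon_k-\upsilon_l}X_l$.
\end{lemma}

\begin{proof}
The derivative $X_k$ of $x\mapsto u(xz)$ is $(\mathrm{Ad}(z^{-1})X_k\,u)(xz)$. Moreover $\mathrm{Ad}(z^{-1})X_k=X_k+\sum_{\upsilon_l>\upsilon_k}p_{kl}(z)X_l$, where $p_{kl}$ is a homogeneous polynomial of degree $\upsilon_l-\upsilon_k$. The required operators have kernels $X_{k,x}\kappa$ and $p_{kl}\kappa$.
\end{proof}

\section{G\aa rding inequalities}\label{sec_garding}

In this section, we state our main results and prove the first of them.

\subsection{Main results}\label{subsec_main}

\begin{definition}
Let $0<\gamma\leq1$. The group $G$ \emph{admits the gain} $\gamma$ if, for every $m\in\bR$ and every non-negative $\sigma\in S^m$, the inequality \eqref{eq_G} holds for some $C$.
\end{definition}

\begin{theorem}\label{thm_general}
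Let $G$ be a graded group with $J$ distinct weights.
\begin{enumerate}
\item Every non-negative $\sigma\in S^m$ satisfies $\Re(\Op(\sigma)u,u)\geq-C\|u\|_{m/2}\|u\|_{m/2-1}$.
\item The group $G$ admits the gain $1/(10J)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm_sharp}
A stratified group admits the gain $1$ if and only if it is abelian or a M\'etivier group.
\end{theorem}

\begin{theorem}\label{thm_two}
A stratified group of step two which is not a M\'etivier group admits the gain $\gamma$ if and only if $\gamma\leq\gamma_*=5-\sqrt{17}$.
\end{theorem}

The proofs of the inequalities apply without change to matrix-valued symbols. The counterexamples are scalar.

Let $\sigma'=\pi(\Lambda)^{-m/2}\sigma\pi(\Lambda)^{-m/2}$. Then $\Op(\sigma)-\Lambda^{m/2}\Op(\sigma')\Lambda^{m/2}\in\Psi^{m-1}$, so each statement is equivalent to its case $m=0$. Until the end of Section \ref{sec_two}, $\sigma\in S^0$ is non-negative and
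$$P=\tfrac12\big(\Op(\sigma)+\Op(\sigma)^*\big)\in\Psi^0.$$

\subsection{Localisation in space}
We fix a real function $a\in\cD(G)$ which is even in each coordinate, with $\|a\|=1$. For $0<r\leq1$, we put $a_y(x)=r^{-Q/2}a(D_{1/r}(y^{-1}x))$. In the next lemma, either $w^\flat=w$ and $e=2$, or $G$ is stratified of step two, $w^\flat$ is the $\fg_2$-component of $w$ and $e=4$.

\begin{lemma}\label{lem_window}
The operator $W_r$ with kernel
$$\int_Ga(w)\,a(wD_{1/r}z)\,\kappa_w(x,z)\,dw,\qquad\kappa_w(x,z):=\kappa(xD_r(w^\flat)^{-1},z),$$
satisfies $|((W_r-\Op(\sigma))u,u)|\lesssim r^e\|u\|^2+\|u\|_{-1/2}^2+r^{-2}\|u\|_{-1}^2$.
\end{lemma}

\begin{proof}
Let $g(z)=\int a(w)a(wz)\,dw$. The kernel of the difference is
$$\int a(w)^2(\kappa_w-\kappa)\,dw+(g(D_{1/r}z)-1)\kappa+\int a(w)\big(a(wD_{1/r}z)-a(w)\big)(\kappa_w-\kappa)\,dw.$$
The first term is $O(r^e)$ in $S^0$ by Taylor's formula, because $a$ is even. We have $g(0)=1$ and $g(z^{-1})=g(z)$, so Lemma \ref{lem_mult} applies to the second term with $n=2$. Since $\kappa_w-\kappa$ is $O(r)$ in $S^0$, it applies to the third term with $n=1$.
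\end{proof}

When $w^\flat=w$, the substitution $y=xD_rw^{-1}$ gives $W_r=\int_Ga_y\Op(\sigma(y,\cdot))a_y\,dy\geq0$. As $2\Lambda^{-1}\leq r^2+r^{-2}\Lambda^{-2}$, we obtain
\begin{equation}\label{eq_window}
P\geq-C(r^2+r^{-2}\Lambda^{-2}),\qquad r>0,
\end{equation}
the case $r>1$ being trivial. Optimising in $r$ proves Part (1) of Theorem \ref{thm_general}.

\subsection{Localisation in scale}
We now make $r$ depend on an auxiliary self-adjoint operator $H\geq1$. We set
$$\psi_s=(2sH)^{1/2}e^{-sH},\qquad P^H=\int_0^\infty\psi_sP\psi_s\,\frac{ds}s,$$
and we note that
\begin{equation}\label{eq_moments}
\int_0^\infty s^{b}\psi_s^2\,\frac{ds}s=c_bH^{-b},\qquad b>-1,\qquad c_0=1.
\end{equation}

\begin{lemma}\label{lem_scale}
Let $n\in\{1,2\}$ and $\delta>0$. Assume that, as a form on vectors with bounded spectral support, $\ad_H^nP$ is a finite sum of terms $H^pBH^q$ with $B$ bounded, $p+q=n-\delta$ and $|p-q|<n$. Then $\pm(P-P^H)\lesssim H^{-\delta}$.
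\end{lemma}

\begin{proof}
We may compress to a spectral subspace on which $H$ is bounded. Let $a$ and $b$ be the spectral variables of $H$ on the left and on the right, and let $x=\log(a/b)$. The map $P\mapsto P^H$ is multiplication by $2\sqrt{ab}/(a+b)=1/\cosh(x/2)$. The map $\ad_H$ is multiplication by $2\sqrt{ab}\sinh(x/2)$. Hence $H^{\delta/2}(P-P^H)H^{\delta/2}$ is the sum of the operators obtained from the $B$'s through the multipliers
$$\frac{1-1/\cosh(x/2)}{(2\sinh(x/2))^n}\,e^{(p-q)x/2}.$$
These are Schwartz functions of $x$. Each of the resulting operators is thus of the form $\int H^{is}BH^{-is}f(s)\,ds$ with $f\in L^1(\bR)$, and is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{thm_general}, Part (2)}
Let $\alpha_i=\frac23+\frac i{3J+3}$ for $1\leq i\leq J+1$. If $\upsilon_k$ is the $i$-th smallest weight, we put $a_k=\alpha_i$, $a_k'=\alpha_{i+1}$ and $\beta_k=a_k/\upsilon_k<1$. We define $H=1+\sum_k|X_k|^{2\beta_k}$ as a sum of forms. With $\nabla_{k,t}=T(e^{tX_k})-1$ and suitable constants $c_k>0$, we have
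\begin{equation}\label{eq_form}
(Hu,v)=(u,v)+\sum_kc_k\int_\bR(\nabla_{k,t}u,\nabla_{k,t}v)\frac{dt}{|t|^{1+2\beta_k}}.
\end{equation}

Let us write $M=\|H^{1/2}u\|$. Then $\|\nabla_{k,t}u\|\lesssim|t|^{\beta_k}M$. In coordinates of the second kind, this gives $\|T(y)u-u\|\lesssim|y|^{\alpha_1}M$, where $|\cdot|$ is a homogeneous quasi-norm. Hence $\|\psi_j(\cR)u\|\lesssim2^{-j\alpha_1}M$ and $\|u\|_{2/3}\lesssim M$. Conversely, $M\lesssim\|u\|_1$ follows from $\|X_ku\|\lesssim\|u\|_{\upsilon_k}$ and the L\"owner--Heinz inequality. Therefore
\begin{equation}\label{eq_compare}
\Lambda^{4/3}\lesssim H\lesssim\Lambda^2.
\end{equation}

The main point is the following estimate.

\begin{lemma}\label{lem_holder}
With $\rho=|t|^{1/\upsilon_k}$, we have $\|[\nabla_{k,t},P]u\|\lesssim\min(\|u\|,\rho^{a_k'}M)$.
\end{lemma}

\begin{proof}
The first bound is trivial, so we may assume $\rho\leq1$. We have
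\begin{equation}\label{eq_duhamel}
[\nabla_{k,t},P]=\int_0^tT(e^{(t-t')X_k})[X_k,P]T(e^{t'X_k})\,dt'.
\end{equation}
If $\upsilon_k$ is the largest weight, then $[X_k,P]$ is bounded and we are done.

Otherwise $a_k'<1$. Let $N$ be the normal subgroup generated by the $X_l$ with $\upsilon_l>\upsilon_k$. For bounded $y\in N$, we have $\|T(y)u-u\|\lesssim|y|^{a_k'}M$. Let $v_i$ be the average of the $T(y)u$ against a smooth probability density on $N$ with compact support, dilated to the scale $2^{-i}$. We write $u=\sum_{i\geq0}u_i$ with $u_0=v_0$ and $u_i=v_i-v_{i-1}$. Then
$$\|u_i\|\lesssim2^{-ia_k'}M,\qquad\|X_lu_i\|\lesssim2^{i\upsilon_l-ia_k'}M\quad(\upsilon_l>\upsilon_k).$$
The formula for $\mathrm{Ad}$ in Lemma \ref{lem_comm} shows that the same bounds hold for $v=T(e^{t'X_k})u_i$ when $|t'|\leq2^{-i\upsilon_k}$. By that lemma and the logarithmic convexity of Sobolev norms,
\begin{align*}
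\|[X_k,P]v\|&\lesssim\|v\|+\sum_{\upsilon_l>\upsilon_k}\|X_lv\|_{\upsilon_k-\upsilon_l}\\
&\lesssim\|v\|+\sum_{\upsilon_l>\upsilon_k}\|v\|^{1-\upsilon_k/\upsilon_l}\|X_lv\|^{\upsilon_k/\upsilon_l}\lesssim2^{i\upsilon_k-ia_k'}M.
\end{align*}
We use \eqref{eq_duhamel} when $2^i\rho\leq1$, and the trivial bound otherwise. This yields
$$\|[\nabla_{k,t},P]u\|\lesssim M\sum_{i\geq0}\min(1,2^i\rho)^{\upsilon_k}2^{-ia_k'}\lesssim\rho^{a_k'}M.\qedhere$$
\end{proof}

Let $\delta=3/(40J)$, so that $2\delta<1-a_k/a_k'$ for all $k$. By Lemma \ref{lem_holder},
$$\Big(\int\|[\nabla_{k,t},P]u\|^2\frac{dt}{|t|^{1+2\beta_k}}\Big)^{1/2}\lesssim\|u\|^{1-a_k/a_k'}M^{a_k/a_k'}.$$
Summing over dyadic spectral blocks of $H$, we may replace the right-hand side by $\|H^{1/2-\delta}u\|$. According to \eqref{eq_form}, $([H,P]u,v)$ is a sum of integrals of
$$([\nabla_{k,t},P]u,\nabla_{k,t}v)-(\nabla_{k,t}u,[\nabla_{k,t},P]v).$$
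Thus $[H,P]=H^{1/2}BH^{1/2-\delta}-H^{1/2-\delta}B^*H^{1/2}$ with $B$ bounded, and Lemma \ref{lem_scale} gives $P\geq P^H-CH^{-\delta}$.

Now $\Lambda^{-2}\lesssim H^{-1}$ by \eqref{eq_compare}. We apply \eqref{eq_window} to $\psi_su$ with $r^2=s^{1/2}$, and \eqref{eq_moments} gives $P^H\geq-CH^{-1/2}$. Finally, $H^{-\delta}\lesssim\Lambda^{-4\delta/3}$ by \eqref{eq_compare} and operator monotonicity. As $4\delta/3=1/(10J)$, Theorem \ref{thm_general} is proved.\qed

\section{Groups of step two}\label{sec_two}

In this section, $G$ is stratified of step two. We prove the inequalities asserted in Theorems \ref{thm_sharp} and \ref{thm_two}; the abelian case is classical \cite{Ho66,LN}.

\subsection{The gain $5-\sqrt{17}$}
Let $(Z_l)$ be a basis of $\fg_2$ and $\langle Z\rangle=(1-\sum_lZ_l^2)^{1/2}$. For $\frac12<\theta<1$, we set
$$H=\Lambda^2+F,\qquad F=\langle Z\rangle^{1/\theta}.$$
These operators commute, and $\Lambda^2\leq H\lesssim\Lambda^{2/\theta}$ because $\langle Z\rangle\lesssim\Lambda^2$.

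\begin{lemma}\label{lem_two}
We have $\pm(P-P^H)\lesssim H^{2\theta-2}$.
\end{lemma}

\begin{proof}
Let $\cO^a$ be the class of operators $B$ with the following property: for every $b\in\bR$, the operator $H^bT(z)BT(z)^{-1}H^{-a-b}$ is bounded, and it is a smooth function of $z\in\exp\fg_2$ in the operator norm.

Clearly $Z_l\in\cO^\theta$. Moreover $\Psi^m\subset\cO^{m/2}$ for $m\geq0$. Indeed, we have $\|H^bu\|\approx\|u\|_{2b}+\|\langle Z\rangle^{b/\theta}u\|$ for $b\geq0$. Operators in $\Psi^0$ preserve both norms, since $[Z_l,\Psi^0]\subset\Psi^0$, and negative values of $b$ follow by duality.

Lemma \ref{lem_comm} gives $[\cL,\Psi^m]\subset\Psi^{m+1}+\sum_l\Psi^mZ_l$. Hence $[\cL,P]\in\cO^\theta$ and
$$[\cL,[\cL,P]]\in\Psi^2+\sum_l\Psi^1Z_l+\sum_{l,l'}\Psi^0Z_lZ_{l'}\subset\cO^{2\theta}.$$

Next, we claim that $[F,\cO^a]\subset\cO^{a+\theta}$. We write $F=F_0-\sum_lZ_lF_l$, where $F_0=\langle Z\rangle^{1/\theta-2}$ and $F_l=Z_lF_0$. These are Fourier multipliers on $\fg_2$ of order less than one, so their kernels $f_l$ satisfy $\int|z||f_l(z)|\,dz<\infty$. For $B\in\cO^a$, we get
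$$[F_l,B]=\int f_l(z)\big(T(z)BT(z)^{-1}-B\big)T(z)\,dz\in\cO^a.$$
The claim follows from $[Z_lF_l,B]=Z_l[F_l,B]+[Z_l,B]F_l$.

As $F$ and $\cL$ commute, we conclude that $\ad_H^2P\in\cO^{2\theta}$. We apply Lemma \ref{lem_scale} with $n=2$ and $p=q=\theta$.
\end{proof}

Let $\gamma=\gamma_*$ and $\theta=1-\gamma/4$. The equation $\gamma^2-10\gamma+8=0$ says that $\gamma/\theta=2-\gamma$. We apply \eqref{eq_window} to $\psi_su$ with $r^2=s^{\gamma/2}$. By \eqref{eq_moments} and Lemma \ref{lem_two},
$$P\geq-C\big(H^{-\gamma/2}+H^{\gamma/2}\Lambda^{-2}\big)\geq-C\big(\Lambda^{-\gamma}+\Lambda^{\gamma/\theta-2}\big)=-2C\Lambda^{-\gamma}.$$
Thus every stratified group of step two admits the gain $\gamma_*$.

\subsection{M\'etivier groups}
We now assume that $G$ is a M\'etivier group. The sharp inequality will follow from a particular case.

\begin{proposition}\label{prop_central}
If $\sigma(x,\pi)$ does not depend on the $\fg_2$-component of $x$, then $P\geq-C\Lambda^{-1}$, where $C$ is controlled by a seminorm of $\sigma$.
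\end{proposition}

\begin{proof}[Proof of the gain $1$, assuming Proposition \ref{prop_central}]
For $y\in G$, we set
$$\sigma^y(x,\pi)=\chi(h)\,\sigma(y\exp h,\pi),$$
where $h$ is the $\fg_1$-component of $y^{-1}x$, and $\chi\in\cD(\fg_1)$ is non-negative and equal to $1$ on a large ball. These symbols are bounded in $S^0$, and Proposition \ref{prop_central} applies to them. The operator $\int a_y\Op(\sigma^y)a_y\,dy$ is the operator $W_r$ of Lemma \ref{lem_window} in the case $e=4$. The same lemma, or directly Lemma \ref{lem_mult} with $b=g-1$, shows that $\int a_y\Lambda^{-1}a_y\,dy\lesssim\Lambda^{-1}+r^{-2}\Lambda^{-2}$. Therefore
$$P\geq-C(r^4+\Lambda^{-1}+r^{-2}\Lambda^{-2}),\qquad r>0.$$
We take $\theta=3/4$ and apply this to $\psi_su$ with $r^2=s^{3/8}$. By Lemma \ref{lem_two} and $\Lambda^2\leq H\lesssim\Lambda^{8/3}$,
$$P\geq-C\big(H^{-1/2}+H^{-3/4}+\Lambda^{-1}+H^{3/8}\Lambda^{-2}\big)\geq-C'\Lambda^{-1}.\qedhere$$
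\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_central}]
We take the Fourier transform in $\fg_2$ and prove the inequality on $L^2(\fg_1)$, uniformly in the dual variable $\zeta$.

\medskip
\noindent{\it Step 1: Weyl calculus.}
The vector fields of the first layer become $ip_k^w$, where the $p_k$ are linear forms on $T^*\fg_1$. The pair $(x,p)$ is a system of coordinates. Up to signs, the Poisson brackets $\{x,p\}$ and $\{p,p\}$ are the identity and $\omega_\zeta$. We put
$$\mu=(1+|\zeta|^2)^{1/4},\qquad\lambda=(\mu^2+|p|^2)^{1/2},\qquad\lambda_0=\mu^{4/3}.$$
Let $a(x,p)=\int\kappa(x,z)e^{i(p,\zeta)\cdot z}dz$. By \eqref{eq_dyadic}, $|\partial_x^\alpha\partial_p^\beta a|\lesssim\lambda^{-|\beta|}$. The frozen operators are the $a(x_0,p)^w$, so these are non-negative.

We use the Weyl--H\"ormander calculus \cite[Sections 18.4--18.6]{Ho85} for the metric $\mathsf g=|dx|^2+|dp|^2/\lambda^2$. It is slowly varying, and its Planck function satisfies $h\lesssim\mu^2/\lambda^2+1/\lambda$. It is also temperate, uniformly in $\zeta$. Indeed, the symplectically dual metric dominates $|dp|^2/\mu^2$, whereas $\lambda\geq\mu$ is a Lipschitz function of $p$. We write $S(m)$ for $S(m,\mathsf g)$.

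The Weyl symbol of $\Op(\sigma)$ is $e^{\pm\frac i2\partial_x\cdot\partial_p}a$, which equals $a$ modulo $S(1/\lambda)$. The symbol of $\Lambda^s$ is in $S(\lambda^s)$, again by \eqref{eq_dyadic}. Hence operators with symbol in $S(1/\lambda)$ are dominated by $C\Lambda^{-1}$, and we may neglect them.

Let $m=\min(1,(\lambda/\lambda_0)^3)$, so that $mh^2\lesssim1/\lambda$. Consider real symbols $q_\iota$ such that $q_0-1\in S(m)$, and such that $(q_\iota)_{\iota\neq0}$ is an $\ell^2$-valued symbol in $S(m^{1/2})$. For any bounded family $(a_\iota)$ in $S(1)$, we have
\begin{equation}\label{eq_IMS}
\sum_\iota q_\iota\#a_\iota\#q_\iota-\sum_\iota q_\iota^2a_\iota\in S(mh^2)\subset S(1/\lambda),
\end{equation}
since the terms of first order cancel in each symmetric product.

\medskip
\noindent{\it Step 2: high frequencies.}
Let $c>0$ be a small constant. We take a partition $1=\sum_{j\geq0}\chi_j(p)^2$. Here $\chi_0$ is supported in $\{\lambda\leq c\lambda_0\}$ and equals $1$ on $\{\lambda\leq c\lambda_0/2\}$, and $\chi_j$ is supported where $\lambda\approx2^jc\lambda_0$ for $j\geq1$. By \eqref{eq_IMS},
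$$a=\chi_0^2a+\sum_{j\geq1}\chi_j\#a\#\chi_j\mod S(1/\lambda).$$
The inequality \eqref{eq_window} holds for almost every $\zeta$ separately. We apply it to $\chi_j^wu$ with $r^{-2}=2^jc\lambda_0$. The sum of the error terms has its symbol in $S(1/\lambda)$. It remains to prove that $(\chi_0^2a)^w\geq-C\Lambda^{-1}$.

\medskip
\noindent{\it Step 3: guiding centres.}
If $\chi_0\neq0$, then $\mu$ is large, and the M\'etivier condition gives $\|\omega_\zeta^{-1}\|\approx\mu^{-2}$. We can therefore write $x=g+Mp$, where $M=O(\mu^{-2})$ is a matrix and the coordinates $g$ Poisson-commute with $p$. The brackets $\{g,g\}$ form a non-degenerate matrix of size $\mu^{-2}$. This symplectic splitting factors $L^2(\fg_1)$ into a tensor product, and $\Lambda$ acts on the $p$ factor. We first fix $g$ and consider
$$b_g(p)=\chi_0(p)^2a(g+Mp,p).$$

The idea is to write $Mp$ as a barycentre of points which do not depend on $p$. Let $1=\sum_{j\geq0}\phi_j(p)^2$, with $\phi_j$ supported where $\lambda\approx2^j\mu$. We put $d_j=4^{-j}$ and $\theta_j=C_08^j/\mu$, with $C_0$ so large that $|Mp|\leq d_j\theta_j/2$ on the support of $\phi_j$. Let $(e_k)_{k\leq n}$ be the basis of $\fg_1$. For $\iota=(j,k,\pm)$, we define
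$$x_\iota=\pm d_je_k,\qquad q_\iota=\chi_0\phi_j\Big(\frac{\theta_j\pm(Mp)_k/d_j}2\Big)^{1/2},$$
and we complete this family with
$$x_0=0,\qquad q_0=\chi_0\Big(1-n\sum_j\theta_j\phi_j^2\Big)^{1/2}.$$
On the support of $\chi_0\phi_j$, we have $\theta_j\approx(\lambda/\lambda_0)^3\lesssim c^3$. So for $c$ small, these symbols are well defined and \eqref{eq_IMS} applies to them. By construction,
$$\sum_\iota q_\iota^2=\chi_0^2,\qquad\sum_\iota q_\iota^2x_\iota=\chi_0^2Mp.$$
On the same support, $\theta_jd_j^2\lesssim1/\lambda$ and $|Mp|^2\lesssim\lambda^2/\mu^4\lesssim1/\lambda$. Taylor's formula at $g$ and \eqref{eq_IMS} now give
$$b_g=\sum_\iota q_\iota\#a(g+x_\iota,\cdot)\#q_\iota\mod S(1/\lambda),$$
uniformly in $g$. Every term of the sum has a non-negative quantisation. Consequently
$$B(g):=\Lambda^{1/2}b_g^w\Lambda^{1/2}+C\geq0.$$

All the derivatives of the operator-valued function $B$ are $O(\lambda_0)$ in norm, because $b_g$ is supported in $\{\lambda\leq\lambda_0\}$. Its anti-Wick quantisation in $g$ is non-negative. By the Calder\'on--Vaillancourt theorem, it differs from the Weyl quantisation by $O(\lambda_0\mu^{-2})=O(1)$. Hence $\Lambda^{1/2}(\chi_0^2a)^w\Lambda^{1/2}\geq-C$, as required.
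\end{proof}

\section{Counterexamples}\label{sec_counter}

In this section, $G$ is stratified. We prove the negative parts of Theorems \ref{thm_sharp} and \ref{thm_two}.

\subsection{Reduction to one variable}
Our symbols will depend on $x$ only through a non-trivial homomorphism $t:G\to\bR$. For an irreducible representation $\pi$, we put $\pi_\xi=e^{i\xi t}\pi$.

We consider data $(q,\mu,\rho,\pi,h)$ of the following kind. The symbol $q(t,\cdot)$ is a polynomial of degree at most two in $t$, whose coefficients do not depend on $x$. The numbers $\mu\geq1$ and $\rho>0$ are scales. The function $h\in\cD(\bR)$ takes its values in a finite-dimensional space of smooth vectors of $\pi$, and $\rho\,\mathrm{supp}\,h\subset(-\frac12,\frac12)$. We set
\begin{align*}
\mathcal Q&=\frac1{2\pi}\iint e^{is\eta}\big(q(\rho s,\pi_{\eta/(\mu\rho)})\hat h(\eta),h(s)\big)\,d\eta\,ds,\\
\mathcal M_\gamma&=\frac1{2\pi}\int\big((1+\mu^2\pi_{\eta/(\mu\rho)}(\cL))^{-\gamma/2}\hat h(\eta),\hat h(\eta)\big)\,d\eta.
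\end{align*}

\begin{lemma}\label{lem_criterion}
Assume that there is a sequence of such data for which
\begin{enumerate}
\item $q(t,\cdot)$ is non-negative for $|t|\leq1$,
\item the coefficients of the symbols $(t,\pi')\mapsto q(t,\mu^{-1}\cdot\pi')$ are bounded in $S^0$,
\item $\Re\mathcal Q/\mathcal M_\gamma\to-\infty$.
\end{enumerate}
Then $G$ does not admit the gain $\gamma$.
\end{lemma}

\begin{proof}
Let $\chi\in\cD((-1,1))$ be non-negative and equal to $1$ on $[-\frac12,\frac12]$. With $n$ indexing the sequence, the symbol
$$\sigma(x,\pi')=\sum_n\chi(t(x)-2n)\,q_n(t(x)-2n,\mu_n^{-1}\cdot\pi')$$
is non-negative and belongs to $S^0$. Suppose that it satisfies \eqref{eq_G}. The inequality then extends to functions with values in a Hilbert space.

We fix $n$ and put
$$U(x)=(\mu\cdot\pi)(x)\,h\big((t(x)-2n)/\rho\big),\qquad u_j=a(D_{1/j}\,\cdot)\,U,$$
where $a\in\cD(G)$ and $a(0)\neq0$. All the left-invariant derivatives of $U$ are bounded, and the kernel of $\sigma$ decreases rapidly at infinity. Hence $\Op(\sigma)u_j=a(D_{1/j}\,\cdot)\Op(\sigma)U+O(1/j)$ uniformly. The support of $u_j$ has measure $O(j^{Q-1})$, and the scalar product of $\Op(\sigma)U(x)$ with $U(x)$ depends only on $t(x)$. Fourier inversion in $t$ gives
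$$j^{1-Q}(\Op(\sigma)u_j,u_j)\longrightarrow\rho\,\mathcal Q\int_{\ker t}|a|^2.$$
The same holds for $\Lambda^{-\gamma}$, with $\mathcal M_\gamma$ in place of $\mathcal Q$. Thus $\Re\mathcal Q\geq-C\mathcal M_\gamma$ for every $n$, contradicting (3).
\end{proof}

Both examples rest on a $2\times2$ model. Let
$$S_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad S_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},$$
and
$$\mathsf M(s,\eta)=\big(1+sS_1+\tfrac\eta2S_2\big)^2+\tfrac1{20}=s^2+\tfrac{\eta^2}4+\tfrac{21}{20}+2sS_1+\eta S_2.$$
Clearly $\mathsf M\geq\frac1{20}$.

\begin{lemma}\label{lem_model}
There exists $\psi\in\cD(\bR;\bC^2)$ such that $(\mathsf M(s,-i\partial_s)\psi,\psi)<0$.
\end{lemma}

\begin{proof}
The operator $b=s+\frac12\partial_s$ satisfies $[b,b^*]=1$, and
$$\mathsf M(s,-i\partial_s)=b^*b+\tfrac32+\tfrac1{20}+2\begin{pmatrix}0&b^*\\b&0\end{pmatrix}.$$
Let $\varphi$ be a unit vector with $b\varphi=0$. On the span of $(b^*\varphi,0)$ and $(0,\varphi)$, this operator has the matrix $\frac1{20}+\left(\begin{smallmatrix}5/2&2\\2&3/2\end{smallmatrix}\right)$. Its lowest eigenvalue is $\frac1{20}+2-\frac12\sqrt{17}<0$. We conclude by density.
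\end{proof}

\subsection{Example: failure of the gain $1$}
We assume that $G$ is neither abelian nor a M\'etivier group.

\begin{lemma}\label{lem_algebra}
There exist $\Xi\in\fg_1\setminus\{0\}$ and $\ell\in\fg^*$ such that $\ell$ vanishes on $[\Xi,\fg]$ but not on $[\fg,\fg]$.
\end{lemma}

\begin{proof}
If $[\Xi,\fg_1]\neq\fg_2$ for some $\Xi\neq0$, we take a non-zero $\ell\in\fg_2^*$ vanishing on $[\Xi,\fg_1]$. Otherwise the step is at least three, and we take any non-zero $\ell\in\fg_3^*$. We define $V(\Xi)\in\fg_1$ by $\langle V(\Xi),Y\rangle=\ell([\Xi,[\Xi,Y]])$. This is an even tangent vector field on the unit sphere of $\fg_1$. If it had no zero, $V/|V|$ would be an even map homotopic to the identity, whereas even maps have even degree. So $V(\Xi)=0$ for some $\Xi\neq0$. As $[\Xi,\fg_1]=\fg_2$, the form $\ell$ vanishes on $[\Xi,\fg_2]$, hence on $[\Xi,\fg]$.
\end{proof}

We choose the homomorphism $t$ with $t(\exp\Xi)=1$, and we denote the Lie algebra of its kernel by $\fn$.Let $\pi$ be the representation attached to $\ell$. It has infinite dimension. The radical of $\ell$ contains $\Xi\notin\fn$, so $\pi$ remains irreducible on $\exp\fn$. In a common realisation, the enveloping algebras of $\fn$ and of $\fg$ are both mapped onto the algebra of differential operators with polynomial coefficients \cite[Sections 2.5 and 4.1]{CG}. Hence $\pi(\Xi)=\pi(\Xi')$ for some $\Xi'$ in the enveloping algebra of $\fn$, which we may take formally skew-adjoint. The formally self-adjoint differential operator $\mathsf p=-i(\Xi-\Xi')$ then satisfies
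$$\pi_\xi(\mathsf p)=\xi\,\mathrm I.$$

We also use Howe's theorem \cite{Howe}: every operator of finite rank made of smooth vectors is the image under $\pi$ of a Schwartz kernel. Let $(e_k)$ be an orthonormal basis of eigenvectors of $\pi(\cL)$, with eigenvalues $0<\lambda_k\to\infty$. For $k$ large, we put
$$\delta=\lambda_k^{-1/4},\qquad h_i=\delta e_i+(1-\delta^2)^{1/2}e_{k+i},\qquad i=1,2,$$
the eigenvalues being arranged in increasing order. We choose invariant symbols $\Theta_i$ and $\Gamma_i$, with Schwartz kernels, such that
$$\Theta_i(\pi)=e_1\otimes e_i^*,\qquad\Gamma_i(\pi)=h_i\otimes e_1^*.$$
The point is that the $\Theta_i$ do not depend on $k$.

For a smooth vector $v$ in any representation, we write
$$f=\delta^{-1}(\Theta_1v,\Theta_2v),\qquad\Gamma f=\Gamma_1f_1+\Gamma_2f_2,\qquad\cN v=(f-\Gamma^*v,\ v-\Gamma f).$$
In the representation $\pi$, we have $\cN h_i=0$. In every representation,
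$$\|f\|^2=\|v\|^2+(f-\Gamma^*v,f)-(v,v-\Gamma f).$$
It follows that, with an absolute constant $C_1$,
\begin{equation}\label{eq_relation}
\|f\|^2\leq\big(1+\tfrac1{320}\big)\|v\|^2+C_1\|\cN v\|^2.
\end{equation}

We define the symbol $q$ by its quadratic form:
\begin{align*}
(q(t)v,v)={}&t^2\|v\|^2+\delta^2\|\mathsf pf\|^2+2\rho t(S_1f,f)+2\rho\delta(S_2\mathsf pf,f)\\
&+\tfrac{21}{20}\rho^2\|f\|^2+c\|\cN v\|^2.
\end{align*}
The parameters are chosen in the following order: first $k$, then $c>0$ small, then $\rho>0$ small. Finally we put $\mu=2\delta/\rho^2$.

\medskip
\noindent{\it Positivity.}
Since $\mathsf p$ is symmetric and $S_1,S_2$ anticommute, $(q(t)v,v)$ is equal to
$$\|(\rho+tS_1+\delta S_2\mathsf p)f\|^2+\tfrac1{20}\rho^2\|f\|^2+t^2(\|v\|^2-\|f\|^2)+c\|\cN v\|^2.$$
By \eqref{eq_relation}, $\|v\|^2-\|f\|^2\geq-\frac1{320}\|f\|^2-C_1\|\cN v\|^2$. So the form is non-negative for $|t|\leq4\rho$ as soon as $16C_1\rho^2\leq c$. For $4\rho\leq|t|\leq1$, we discard $\|(\rho+\delta S_2\mathsf p)f\|^2$ in the definition of $q$ and get
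$$(q(t)v,v)\geq(t^2-4\rho|t|)\|v\|^2+(c-2C_1\rho)\|\cN v\|^2\geq0.$$

\medskip
\noindent{\it Bounds.}
The first two terms of $q$ do not depend on $k$. The others carry a factor $c$ or $\rho$. Apart from the identity, all the coefficients have Schwartz kernels. These kernels stay bounded when $c$ and $\rho$ are small enough, and so Condition (2) of Lemma \ref{lem_criterion} holds.

\medskip
\noindent{\it Test function.}
We take $h(s)=\psi_1(s)h_1+\psi_2(s)h_2$, with $\psi$ as in Lemma \ref{lem_model}. The relevant representations are the $\pi_\xi$ with $\xi=\eta/(\mu\rho)=\rho\eta/(2\delta)$. On Schwartz kernels, they differ from $\pi$ by $O(|\xi|)$. Hence, with constants depending on $k$,
$$\rho^{-2}\mathcal Q=(\mathsf M(s,-i\partial_s)\psi,\psi)+O_k(c+\rho).$$
This gives $\Re\mathcal Q\leq-c_0\rho^2$, with $c_0>0$ independent of $k$.

On the other hand, $\pi_\xi(\cL)\geq\frac14\pi(\cL)$ for small $\xi$, and the other values of $\xi$ contribute $O(\rho^\infty)$ to $\mathcal M_1$. By operator monotonicity,
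$$\mathcal M_1\lesssim\mu^{-1}(\delta^2+\lambda_k^{-1/2})=\delta\rho^2.$$
Since $\delta\to0$ as $k\to\infty$, Lemma \ref{lem_criterion} applies with $\gamma=1$. This completes the proof of Theorem \ref{thm_sharp}.\qed

\subsection{Example: optimality of $5-\sqrt{17}$}
We now assume that $G$ has step two, and that $\omega_{\zeta_0}$ is degenerate for some $\zeta_0\neq0$. To get the exact exponent, we replace the term $c\|\cN v\|^2$, on which we had no quantitative control, by an explicit one.

\medskip
\noindent{\it Step 1: an oscillator.}
We choose a basis $X,Y,U_1=\Xi,U_2,\ldots$ of $\fg_1$ such that $\omega_{\zeta_0}(X,Y)=1$, the vector $\Xi$ is in the kernel of $\omega_{\zeta_0}$, and the $U_i$ are $\omega_{\zeta_0}$-orthogonal to $X$ and $Y$. Let $t$ be the coordinate dual to $\Xi$. We put
$$\cL_0=-X^2-Y^2,\qquad\cL=\cL_0-\sum_iU_i^2,\qquad\mathsf a=(X-iY)/\sqrt2.$$
Consider an irreducible representation with central character $\zeta$ close to $\zeta_0$, and let $\tau=\zeta([X,Y])\approx1$. Its space factors as $\ell^2(\bN_0)\otimes\cH'$. Writing vectors as sequences $v=(v_k)$ in $\cH'$, we have
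$$(\mathsf av)_k=\sqrt{\tau(k+1)}\,v_{k+1},\qquad(\cL_0v)_k=\tau(2k+1)v_k.$$

Let $\alpha=(\gamma_*-2)/4\in(-\frac12,0)$. We introduce the left-invariant differential operator
$$\mathsf W=\mathsf a^2-\mathsf a^*\mathsf a-(2\alpha+\tfrac32)[\mathsf a,\mathsf a^*],$$
which is homogeneous of degree two. It acts by
$$(\mathsf Wv)_k=\tau\big(\sqrt{(k+1)(k+2)}\,v_{k+2}-(k+2\alpha+\tfrac32)v_k\big).$$
The recurrence $\mathsf Wg=0$ reads $g_{k+2}/g_k=1+2\alpha/k+O(k^{-2})$. We fix the positive solution such that $g_k/k^\alpha\to1$.

Given $v$, we write $v_k=g_kf_k$ and $f=(f_0,f_1)$. We let $v^\circ_k=g_kf_{k\bmod2}$. Then
$$\cE(v)^2:=\|(1+\cL_0)^{-1}\mathsf Wv\|^2\approx\sum_kg_k^2\|f_{k+2}-f_k\|^2.$$
The Cauchy--Schwarz inequality gives $\|v_k-v_k^\circ\|\lesssim(1+k)^{1/2}\cE(v)$. Hence
\begin{equation}\label{eq_hardy}
\|1_{k\leq K}(v-v^\circ)\|\lesssim K\,\cE(v),\qquad K\geq1.
\end{equation}

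\medskip
\noindent{\it Step 2: the reduced problem.}
For $\eps$ small and $K$ large, we set
$$\rho=\eps/K,\qquad\nu=\rho K^{\alpha+1/2},\qquad\mu=(\rho\nu)^{-1}=\eps^{-2}K^{3/2-\alpha},$$
and, for $t=\rho s$,
$$\Phi(v)=\|(1+\cL_0/K)^{-1}(t+\rho K^{-1/2}\mathsf a)v\|.$$
The integrals $I_j=\frac12\int_0^\infty y^{2\alpha+j/2}(1+2y)^{-2}dy$ converge for $j=0,1,2$, and $I_1^2<I_0I_2$. So the matrix
$$A(s)=I_0s^2+2I_1sS_1+I_2$$
is comparable to $1+s^2$. Completing the square and rescaling $s$ by $I_1/I_0$, we see that there is a Hermitian quadratic polynomial $B(\eta)$, bounded below, such that $A(s)+B(\eta)$ is a positive multiple of $\mathsf M$ in rescaled conjugate variables. Thus there are $c_0>0$ and $\psi=(\psi_0,\psi_1)\in\cD(\bR;\bC^2)$ with
\begin{equation}\label{eq_AB}
A(s)+B(\eta)\geq c_0,\qquad\big((A(s)+B(-i\partial_s))\psi,\psi\big)<0.
\end{equation}

\begin{lemma}\label{lem_far}
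Let $s_0$ be large and $\delta>0$. If $\eps$, $|\tau-1|$ and $1/K$ are small enough, then
\begin{align*}
\nu\,(A(s)f,f)^{1/2}&\leq(1+\delta)\Phi(v)+\delta\,\cE(v)&&\text{for }|s|\leq s_0,\\
\nu s_0\|f\|&\leq C\big(\Phi(v)+\cE(v)\big)&&\text{for }|s|\geq s_0,
\end{align*}
where $C$ does not depend on $s_0$.
\end{lemma}

\begin{proof}
For $|s|\leq s_0$, we keep only the indices $k\leq MK$ in $\Phi$. By \eqref{eq_hardy}, replacing $v$ by $v^\circ$ costs at most $C_{M,s_0}\,\rho K\cE=C_{M,s_0}\,\eps\cE$. For $v^\circ$, the square of the truncated norm is $\nu^2$ times a Riemann sum for $(A(s)f,f)$. It is as close as we wish to this value when $M$ and then $K$ are large and $\tau$ is close to $1$. This proves the first inequality.

For $|s|\geq s_0$, we keep the indices $k\leq K$. The recurrence gives $\|1_{k\leq K+1}v\|\lesssim\|1_{k\leq K}v\|+\cE$. So for $s_0$ large, $s_0\rho\|1_{k\leq K}v\|\lesssim\Phi+\rho\cE$. By \eqref{eq_hardy},
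$$\nu s_0\|f\|\approx s_0\rho\|1_{k\leq K}v^\circ\|\lesssim\Phi+(\rho+s_0\eps)\cE.\qedhere$$
\end{proof}

\medskip
\noindent{\it Step 3: the symbol.}
Let $\pi$ be an irreducible representation with central character $\zeta_0$. It is scalar on $\Xi$, and after twisting by a character we may assume $\pi(\Xi)=0$. In this representation, $\cL-\cL_0$ acts on $\cH'$. We fix a unit eigenvector $w\in\cH'$ of this operator, with eigenvalue $e$.

We choose cut-offs with values in $[0,1]$: a function $\vartheta\in\cD(\bR)$ equal to $1$ on $[0,e+2]$, and a function $\chi\in\cD(\fg_2^*)$ supported very close to $\zeta_0$, with $\chi(\zeta_0)=1$. Let $\Pi$ be the projection on the component $k=0$, and put
$$\Theta_0=g_0^{-1}\chi(\zeta)\,\Pi\vartheta(\cL)\Pi,\qquad\Theta_1=g_1^{-1}\chi(\zeta)\,\tau^{-1/2}\,\Pi\vartheta(\cL)\Pi\,\mathsf a.$$
These symbols have Schwartz kernels. Indeed, $\vartheta(\cL)$ has one, and after a cut-off in $\tau$ the projection $\Pi$ is given by a Schwartz function on the Heisenberg subgroup generated by $X$ and $Y$. With $\Theta=(\Theta_0,\Theta_1)$, we define
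\begin{align*}
(q(t)v,v)={}&\|(1+\cL)^{-1}\mathsf Wv\|^2+\|(1+\cL/K)^{-1}(t+\rho K^{-1/2}\mathsf a)v\|^2\\
&+\nu^2\big(B(-i\Xi/\nu)\Theta v,\Theta v\big).
\end{align*}
After dilation by $\mu$, the first two terms are built from
$$(\mu^2+\cL)^{-1}\mathsf W,\qquad\Big(1+\frac{\cL}{K\mu^2}\Big)^{-1},\qquad\Big(1+\frac{\cL}{K\mu^2}\Big)^{-1}\frac{\mathsf a}{\mu\sqrt K},$$
which are bounded in $\Psi^0$. The third term has a bounded Schwartz kernel before dilation, because $B$ is quadratic and $\nu\leq1$. So Condition (2) of Lemma \ref{lem_criterion} holds.

\medskip
\noindent{\it Step 4: positivity.}
Only the representations with $\zeta\in\mathrm{supp}\,\chi$ need to be considered. There, we can write $\chi(\zeta)\Pi\vartheta(\cL)\Pi=\Pi\otimes\mathsf C$, where $\mathsf C$ is a self-adjoint contraction of $\cH'$. Then $\Theta v$ is the pair $f$ associated with the vector $\mathsf Cv$, placed in the component $k=0$.

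We decompose $U_i=U_i'+U_i''$, where $U_i'$ is $\omega_\zeta$-orthogonal to $X$ and $Y$, and $U_i''$ is a combination of $X$ and $Y$ with coefficients $O(|\zeta-\zeta_0|)$. The operators $U_i'$ act on $\cH'$. The products $U_i'\mathsf C$ and $U_i'^2\mathsf C$ are uniformly bounded, since $\vartheta(\cL)$ has a Schwartz kernel. Expanding $\cL=\cL_0-\sum_i(U_i'+U_i'')^2$, we get
$$\|(b+\cL)\,\mathsf C\,(b+\cL_0)^{-1}\|\leq1+O(b^{-1/2}+|\zeta-\zeta_0|),\qquad b\geq1.$$
We take adjoints, and we use $b=1$ and $b=K$. As $\mathsf C$ commutes with $\mathsf a$ and $\mathsf W$, this shows that $\cE(\mathsf Cv)$ is at most a fixed multiple of the first norm in $q$. It also shows that $\Phi(\mathsf Cv)$ is at most $1+\delta$ times the second, if $K$ is large and $\mathrm{supp}\,\chi$ is small.

We now apply Lemma \ref{lem_far} to $\mathsf Cv$. We first choose $s_0$ so large that, for $|s|\geq s_0$, the first two terms of $q$ exceed $\nu^2|\inf B|\,\|\Theta v\|^2$. We then choose $\delta$ so small that, for $|s|\leq s_0$, they exceed $\nu^2((A(s)-c_0)\Theta v,\Theta v)$. This fixes $\eps$ and $\chi$. By \eqref{eq_AB} and the spectral theorem for $-i\Xi$, the form $q(t)$ is non-negative for all $t$ and all large $K$.

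\medskip
\noindent{\it Step 5: the test function.}
In the representation $\pi$, we take
$$h(s)_k=\vartheta(k/K^2)\,g_k\,\psi_{k\bmod2}(s)\,w.$$
We have $\eta/(\mu\rho)=\nu\eta$. On vectors of this form, $\pi_{\nu\eta}(\cL)$ acts as $2k+1+e+\nu^2\eta^2$, and $\pi_{\nu\eta}(-i\Xi/\nu)=\eta$.

Let $K\to\infty$, and recall that $\nu^2=\eps^2K^{2\alpha-1}$. The first term of $q$ only sees the cut-off, and it contributes $O(K^{2(2\alpha-1)})=o(\nu^2)$ to $\mathcal Q$. By dominated convergence, the second term contributes $\nu^2((A(s)\psi,\psi)+o(1))$, and the third contributes $\nu^2((B(-i\partial_s)\psi,\psi)+o(1))$. So by \eqref{eq_AB}, $\Re\mathcal Q\leq-c\nu^2$ for some $c>0$. Now $\nu^2\approx\mu^{-\gamma_*}$, because
$$\frac{1-2\alpha}{3/2-\alpha}=\frac{8-2\gamma_*}{8-\gamma_*}=\gamma_*.$$
On the other hand, for $\gamma>\gamma_*=4\alpha+2$,
$$\mathcal M_\gamma\lesssim\mu^{-\gamma}\sum_k(1+k)^{2\alpha-\gamma/2}\lesssim\mu^{-\gamma}.$$
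Lemma \ref{lem_criterion} shows that $G$ admits no gain $\gamma>\gamma_*$. This completes the proof of Theorem \ref{thm_two}.\qed

\section{Applications}\label{sec_app}

\subsection{Defect measures}
Our first application returns to the question raised in \cite{FF}.

\begin{corollary}
Let $G$ be a graded group, let $\sigma\in S^0$, and let $(u_k)$ converge weakly to $0$ in $L^2(G)$, with supports in a fixed compact set. Then
$$\limsup\|\Op(\sigma)u_k\|\leq\sup_{x,\pi}\|\sigma(x,\pi)\|\ \limsup\|u_k\|.$$
If $\sigma$ is non-negative, then $\Re(\Op(\sigma)u_k,u_k)\geq-C\|u_k\|_{-1}\to0$.
\end{corollary}

\begin{proof}
The norms $\|u_k\|_{-s}$ tend to $0$ for $s>0$, by Rellich's theorem. The second assertion is Theorem \ref{thm_general} (1). The first follows by applying it to the symbol $(\sup\|\sigma\|)^2-\sigma^*\sigma$.
\end{proof}

These are the positivity and continuity properties on which G\'erard's construction \cite{Ge} is based. They are obtained here from an inequality, with an explicit error term and without any homogeneity assumption on the symbol.

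\subsection{Dissipative equations}
The gain is also the largest order for which the sign of the symbol guarantees an energy estimate.

\begin{corollary}
Let $0<m\leq1$.
\begin{enumerate}
\item Assume that $G$ admits the gain $m$, and let $\sigma\in S^m$ with $\sigma+\sigma^*\geq0$. Then the solutions $u\in C^1([0,T];\cS(G))$ of $\partial_su+\Op(\sigma)u=0$ satisfy $\|u(s)\|\leq e^{Cs}\|u(0)\|$.
\item Otherwise, there is a symmetric operator $P\in\Psi^m$, with non-negative symbol modulo $S^{m-1}$, such that $e^{-s\tilde P}$ is unbounded for every $s>0$ and every self-adjoint extension $\tilde P$ of $P$.
\end{enumerate}
\end{corollary}

\begin{proof}
Modulo a bounded operator, the real part of $\Op(\sigma)$ is that of $\Op(\frac12(\sigma+\sigma^*))$. So Part (1) follows from \eqref{eq_G} with $\gamma=m$ and Gr\"onwall's lemma. For Part (2), we take the real part of a counterexample of order $m$. It is not bounded below on $L^2(G)$.
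\end{proof}

Thus, on $\mathbb H_n$ the energy estimate holds up to order one, as it does on $\bR^n$. On $\bR\times\mathbb H_n$, it holds exactly up to order $5-\sqrt{17}$.

\end{document}
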